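\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\Prob}{\mathbb P}

\begin{document}
\title[Fast growth in typical families of surface diffeomorphisms]
{Thick Cantor intersections and fast growth of the number of
periodic points in typical families of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed surface we construct a $C^2$-open set of diffeomorphisms with the following property. For a generic $C^2$ one-parameter family in this set, and for Lebesgue almost every parameter, the number of attracting points of period $n$ exceeds a sequence prescribed in advance for infinitely many $n$. The same holds for generic $C^1$ families with any number of parameters. This answers Arnold's problem on the growth of the number of periodic points in the negative for $C^2$ surface diffeomorphisms, where parablenders are not available. The proof rests on the Hausdorff dimension of intersections of thick Cantor sets.
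\end{abstract}
\maketitle

\section{Introduction}
Artin and Mazur \cite{AM} proved that for a dense set of diffeomorphisms the number of isolated points of period $n$ grows at most exponentially. On surfaces this is not the generic behavior. Thick horseshoes produce open sets of diffeomorphisms with homoclinic tangencies \cite{New,PT}, tangencies of all orders are dense there \cite{GTS}, and Kaloshin \cite{Kal} deduced that arbitrarily fast growth is locally generic.

A generic set may be invisible to Lebesgue measure. Following Kolmogorov and Arnold, a property is called \emph{typical} if it holds at almost every parameter of a generic finite-parameter family. Arnold \cite[Problem 1992-13]{Arn} asked for a proof that at most exponential growth is typical. It has similarly been conjectured that a typical surface diffeomorphism has finitely many sinks \cite{PT,TY}. For results in the expected direction, under the different notion of prevalence, see \cite{GK,KH}.

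Berger gave counterexamples in finite smoothness, both for sinks \cite{B1,B2} and for Arnold's problem \cite{B3}. They are diffeomorphisms in dimension at least three, and non-invertible maps in dimension two. Asaoka \cite{Asa} settled the area-preserving version of Arnold's problem by KAM theory. These works leave open the space of all diffeomorphisms of a surface.

This paper treats that case. We start from an idea of Saiki, Takahasi and Yorke \cite{STY}. In their construction of robust heterodimensional cycles, thickness does the work usually done by a blender, and a theorem of Hunt, Kan and Yorke \cite{HKY} shows that the non-transverse intersections form a set of large Hausdorff dimension. We use such a set, of tangencies, in place of Berger's parablender.

\subsection{Thick horseshoes with folds}\label{model}
Let $M$ be a closed surface, with a chart containing $R=[-1,1]^2$. Let $T_0$ be the constant in Theorem~\ref{hky}. Put $\gamma=1-10^{-4}$ and fix
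\[2^{-1/\gamma}<\lambda<\mu<1/2\quad\text{with}\quad \lambda/(1-2\lambda)>1000\,T_0.\]
Let $\mathcal H$ be the open set of $f\in{\rm Diff}^2(M)$ having two branches $(x,y)\mapsto(x',y')$ of the form
\[x=A_\pm(x',y),\qquad y'=B_\pm(x',y),\qquad (x',y)\in R,\]
where $A_\pm$ and $B_\pm$ are sufficiently $C^2$-close to $\mu x'\pm1/2$ and $\lambda y\pm1/2$. The domains of the branches are two vertical strips. Let $V$ be their union, and $H=f(V)$.

The points whose forward orbit stays in $V$ with itinerary $v$ form a \emph{stable leaf} $x=g_v(y)$. Those whose preimages all lie in $V$ with itinerary $u$ form an \emph{unstable leaf} $y=h_u(x)$. A \emph{tangency} consists of an \emph{exit point} $q\in{\rm int}R\setminus V$ on a leaf $u$ and an \emph{entry point} $z=f^\ell(q)\in{\rm int}R\setminus H$ on a leaf $v$, with $\ell\geq1$, such that the $f^\ell$-image of the first leaf is tangent to the second at $z$. A quadratic tangency is called a \emph{fold}. A fold is \emph{thick} if neither $u$ nor $v$ is eventually constant. Set
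\[\mathcal U=\{f\in\mathcal H\colon f\text{ has a thick fold}\}.\]
This set is non-empty and $C^2$-open, see Section~\ref{robust}.

\subsection{Statements of results}
For $k,d\ge1$ and $2\le r\le\infty$, let $\mathcal F^{d,r}_k$ be the space of families $(f_a)_{a\in[0,1]^k}$ in $\mathcal U$ whose derivatives $\partial_a^i\partial_z^jf_a(z)$, $|i|\le d$, $|j|\le r$, exist and are continuous. It carries the topology of uniform convergence of these derivatives. Let $\mathcal F_A$ be the space of one-parameter families in $\mathcal U$ which are $C^2$ in $(a,z)$, with the $C^2$ topology. This is the space in Arnold's definition. All of them are Baire spaces.

Let $S_n(f)$ be the number of hyperbolic attracting periodic points of least period $n$. Fix an arbitrary sequence $(\Lambda_n)$ of positive numbers.

\begin{theorema}
For a generic family in $\mathcal F_A$, and for a generic family in $\mathcal F^{2,r}_1$, $2\le r\le\infty$,
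\begin{equation}\label{fast}
\limsup_{n\to\infty}\frac{S_n(f_a)}{\Lambda_n}=\infty\quad\text{for Lebesgue almost every }a.
\end{equation}
\end{theorema}

Thus at most exponential growth is not typical in ${\rm Diff}^2(M)$. With one derivative in the parameter, we can allow any number of parameters.

\begin{theoremb}
For all $k\ge1$ and $2\le r\le\infty$, a generic family in $\mathcal F^{1,r}_k$ satisfies \eqref{fast}.
\end{theoremb}

Both theorems come from the possibility of stopping a tangency from unfolding. A tangency is \emph{persistent} on a cube of parameters if it exists at every parameter of the cube, with the same $u,v,\ell$ and a smoothly varying entry point. Smooth always means $C^\infty$.

\begin{theoremc}
Let $d=1$ and $k\ge1$, or $d=2$ and $k=1$. Every smooth family in $\mathcal U$ can be approximated in $\mathcal F_k^{d,\infty}$ by smooth families which have a persistent fold on each of finitely many disjoint cubes, of total measure arbitrarily close to $1$.
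\end{theoremc}

We do not know whether these results hold for $d\geq3$, or for $d=2$ and $k\ge2$. We need both laminations to be thick, so we say nothing about small neighborhoods of a single dissipative tangency.

\subsection{Outline of the proofs}
The \emph{velocity} of a fold is the derivative of its splitting with respect to the parameter. An orbit passing near two folds can be a new fold, whose velocity is any prescribed combination of the two velocities. In particular they can cancel. If $\e^{-2}$ is the expansion between the two folds, the second derivative of the new splitting has size $\e^{-4}$. For Theorem~A we cancel this too. A stable leaf pulled back through a third fold has a square-root singularity in the parameter, and at the right distance from the singularity it has the required second derivative.

These cancellations ask for past and future itineraries prescribed up to a high power of $\e$, which the gap lemma does not provide. Each choice of itineraries works only in a thin tube in a finite-dimensional space of perturbations. The direction of the tube is given by the positions of the folds. Since these positions form a set of dimension greater than $1/2$, the tubes fill a definite proportion of arbitrarily small balls around a given perturbation. So almost every perturbation works.

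The estimate for tubes follows C\'ordoba's $L^2$ argument for the Kakeya problem \cite{Cor}, and one step follows Kaufman's proof of the projection theorem \cite{Kau}. That thick horseshoes create and destroy tangencies simultaneously was found by Kan, Ko\c cak and Yorke \cite{KKY}. The passage from Theorem~C to \eqref{fast} is a version with parameters of arguments in \cite{GTS,Kal}.

\subsection{Comparison with the parablender approach}
The plan of making a slowly unfolding tangency persistent, and then applying Baire's theorem, is Berger's \cite{B1}. His parablenders give slow tangencies at every parameter and to any finite order, because the jets of their leaves cover an open set. A horseshoe of a surface diffeomorphism has no such covering property. On the other hand, the results of \cite{B1,B2,B3} hold in particular open sets of families, while ours concern all families in an open set of maps. A statement of this form is asked for in \cite{B1} and conjectured, for every small parameter, in \cite{B3}.

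Berger, Crovisier and Pujals \cite{BCP} obtain infinitely many sinks on an open and dense set of parameters, for local diffeomorphisms of surfaces. Mints and Turaev \cite{MT} obtain persistent tangencies for a dense set of families in any Newhouse domain, surfaces included, in all smoothness classes $C^r$, $2\le r\le\infty$. Their tangencies persist on a ball of uncontrolled size. The new point in Theorem~C is the control of the measure.

\subsection{Structure of the paper}
Section~2 collects the tools. Section~3 constructs orbits through two and three folds. Section~4 estimates the measure of the perturbations for which they exist, and proves the theorems.

\section{Main tools}
Section~\ref{cantor} concerns Cantor sets, Section~\ref{hyp} the horseshoe, and Section~\ref{tubes} unions of tubes. We write $X\lesssim Y$ for $X=O(Y)$, and $X\asymp Y$ if also $Y\lesssim X$.

\subsection{Intersection of Cantor sets}\label{cantor}
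For the definition of thickness see \cite{New,PT}. A monotone map whose difference quotients vary by a factor at most $C$ divides thickness by at most $C$. Two Cantor sets in $\mathbb R$ are \emph{interleaved} if each meets the interior of the convex hull of the other.

By \cite[p.881]{HKY}, two interleaved Cantor sets of thickness at least $T$, with $T$ large, have in common a Cantor set of thickness at least $\sqrt T/2$. A Cantor set of thickness $T$ has Hausdorff dimension at least $\log2/\log(2+1/T)$ \cite[p.77]{PT}. As in \cite{STY}, we combine these facts.

\begin{theorem}\label{hky}
There is $T_0>1$ such that the intersection of two interleaved Cantor sets of thickness greater than $T_0$ has Hausdorff dimension greater than $1/2$.
\end{theorem}

\begin{lemma}\label{gap}
Let $K_1,K_2$ be Cantor sets of thickness greater than $256T_0$, with convex hulls $I_1,I_2$. Suppose the difference quotients of $F\colon I_1\times I_2\to\mathbb R$ in the $i$-th variable lie between $\beta_i/4$ and $4\beta_i$, where $\beta_i\ne0$. Suppose some $(u,v)\in K_1\times K_2$ satisfies
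\[4|F(u,v)|<\min\{|\beta_1|\,{\rm dist}(u,\partial I_1),\ |\beta_2|\,{\rm dist}(v,\partial I_2)\}.\]
Then the zeros of $F$ in $K_1\times K_2$ project onto a subset of $K_2$ of dimension greater than $1/2$.
\end{lemma}
\begin{proof}
The functions $F(u,\cdot)$ and $F(\cdot,v)$ vanish at interior points. The zero set of $F$ is therefore a monotone arc with endpoints on $\partial(I_1\times I_2)$. Extend it with slope $-\beta_1/\beta_2$ to the graph of a homeomorphism $\psi$ of $\mathbb R$. The difference quotients of $\psi$ vary by a factor at most $256$, and $\psi(K_1)$ and $K_2$ are interleaved. Apply Theorem~\ref{hky}.
\end{proof}

\subsection{Hyperbolic estimates}\label{hyp}
For a word $w$ of length $n$, the corresponding branch of $f^n$ sends $(A_w(x,y),y)$ to $(x,B_w(x,y))$, for $(x,y)\in R$. At a given map we identify itineraries $u$ and $v$ with the numbers $h_u(0)$ and $g_v(0)$. They form Cantor sets $K^u$ and $K^s$. For $u$ or $v$ in a gap, we define $h_u$ or $g_v$ by linear interpolation. The following estimates are standard, cf.~\cite{PT,PY}.

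\begin{prop}\label{hs}
There are $2^{-1/\gamma}<\lambda_-<\lambda_+<\mu_-<\mu_+<1/2$ such that the following hold in $\mathcal H$.
\begin{itemize}
\item[(a)] $\mu_-^n\le\partial_xA_w\le\mu_+^n$ and $\lambda_-^n\le\partial_yB_w\le\lambda_+^n$.
\item[(b)] Every cylinder of $K^s$ has thickness greater than $256T_0$, and $(g_v-g_{\tilde v})/(v-\tilde v)\in[1/2,2]$. The uniform Bernoulli measure on a cylinder of diameter $\varrho$ gives mass $O(\theta^\gamma)$ to any interval of length $\theta\varrho$.
\item[(c)] Consider a smooth family $(f_p)$ with $p$ in a compact ball, and any $C^N$ norm in $(x,y,p)$. Then $\|A_w\|,\|g_v\|\lesssim1$ and $\|\log\partial_xA_w\|\lesssim n$. Two of the functions $A_w,g_v$ whose words share the first $j$ letters differ by $O(2^{-j})$. In particular $\|\partial_xA_w\|\lesssim2^{-n}$, and $\|g_v-g_{\tilde v}\|\lesssim|v-\tilde v|^\gamma$ for $v,\tilde v\in K^s$.
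\end{itemize}
The statements symmetric to {\rm (b), (c)} hold for $K^u$, $B_w$, $h_u$ and the last $j$ letters.
\end{prop}
\begin{proof}
The equations $x_j=A_{w_j}(x_{j+1},y_j)$, $y_{j+1}=B_{w_j}(x_{j+1},y_j)$, with $x_n=x$ and $y_0=y$, define a uniform contraction in the supremum norm. So all derivatives of the solution are bounded independently of $w$. The slopes of the images of a horizontal line satisfy $\sigma_0=0$ and
\[\sigma_{j+1}=\partial_xB_{w_j}+\frac{\sigma_j\,\partial_yB_{w_j}\,\partial_xA_{w_j}}{1-\sigma_j\partial_yA_{w_j}},\qquad
\partial_xA_w=\prod_{j<n}\frac{\partial_xA_{w_j}}{1-\sigma_j\partial_yA_{w_j}}.\]
The recursion is a contraction, so the $\sigma_j$ are small and have bounded derivatives. This gives (a) and the bound on $\log\partial_xA_w$.

Changing $(x,y)$ moves $(x_j,y_j,\sigma_j)$ by $O((2/3)^j+(2/3)^{n-j})$. The branches being $C^2$-close to affine, $\partial_xA_w$ varies over $R$ by a factor close to $1$. Hence every gap is flanked by two cylinders about $\mu/(1-2\mu)$ times as long. If $w$ is the longest common prefix of $v,\tilde v$, then $g_v(y)-g_{\tilde v}(y)=A_w(x,y)-A_w(\tilde x,y)$. Here $x-\tilde x$ is close to its value in the affine model, which is independent of $y$ and bounded away from $0$. This gives the ratio in (b). It also shows that subcylinders $j$ generations deeper are at relative distance $\gtrsim2^{-j/\gamma}$ from each other, which gives the mass bound.

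Functions whose words share $j$ letters differ by at most $2\mu_+^j$ in $C^0$. As $\mu_+<1/2$, interpolation with the bounds on higher derivatives gives (c).
\end{proof}

\subsection{Unions of thin tubes}\label{tubes}
Let $\mathsf m_1,\dots,\mathsf m_J$ be probability measures on $R$ such that
\begin{equation}\label{frost}
\mathsf m_i(B(z,\theta))\lesssim\theta^{1/2}\quad\text{for all }z,\theta.
\end{equation}
Let $z=(z_i)$ have law $\prod\mathsf m_i$. Jointly with $z$, let $\Psi$ be a random $C^1$ map from the $\e$-ball around $s^0\in(\mathbb R^2)^J$ to $\mathbb R^J$. For $0<\delta_*\le\e^2$, its \emph{tube} is $\mathcal T=\{(s,t)\colon|t-\Psi(s)|<\delta_*\}$.

\begin{lemma}\label{kak}
Let $\e$ be small, and assume the following.
\begin{itemize}
\item[(K1)] $\Psi(s^0)=t^0+O(\e)$ and $d\Psi_i=-z_i\cdot ds_i+O(\e^{3/4})$.
\item[(K2)] $\Prob(|\Psi_i(s^0)-t_i|\le\theta_i\e\text{ for all }i\mid z)\lesssim\prod\theta_i^\gamma$ for all $t$ and all $\theta_i\ge\e^{1/2}$.
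\item[(K3)] If $\Psi,\tilde\Psi$ are conditionally independent copies with the same $z$, and $s$ is uniform in the ball, then $\Prob(|\Psi(s)-\tilde\Psi(s)|\le2\delta_*)\lesssim\e^{-1/8}(\delta_*/\e)^J$.
\end{itemize}
Then the union of the tubes over any event of probability at least $1/2$ lies in an $O(\e)$-ball around $(s^0,t^0)\in\mathbb R^{3J}$, and has measure $\gtrsim\e^{3J}$.
\end{lemma}
\begin{proof}
Each tube has measure $\asymp\e^{2J}\delta_*^J$. By the Cauchy--Schwarz inequality, it suffices to prove $\mathbb E|\mathcal T\cap\mathcal T'|\lesssim\e^J\delta_*^{2J}$ for two independent tubes. Put $\theta_i=|z_i-z_i'|$.

Suppose all $\theta_i\ge\e^{1/2}$. Let each $s_i$ vary in the direction of $z_i'-z_i$, and fix the other $J$ coordinates. By (K1), the map $((\Psi_i-\Psi_i')/\theta_i)_i$ has derivative $I+O(\e^{1/4})$. Hence $|\mathcal T\cap\mathcal T'|\lesssim\e^J\delta_*^{2J}/\prod\theta_i$. The tubes meet only if $|\Psi_i(s^0)-\Psi_i'(s^0)|\lesssim\theta_i\e$ for all $i$. By (K2), these pairs contribute $\lesssim\e^J\delta_*^{2J}\,\mathbb E\prod\theta_i^{\gamma-1}$, and the expectation is finite by \eqref{frost}.

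For the other pairs put $F_z=\mathbb E(1_{\mathcal T}\mid z)$ and use $2\int F_zF_{z'}\le\int F_z^2+\int F_{z'}^2$. Given $z$, the probability that some $\theta_i<\e^{1/2}$ is $O(\e^{1/4})$. By (K3), $\mathbb E\int F_z^2\lesssim\e^{-1/8}\e^J\delta_*^{2J}$. This completes the proof.
\end{proof}

\section{Main constructions}
In Section~\ref{robust} we show that thick folds are robust and abundant. Section~\ref{setup} fixes perturbations and itineraries. Orbits through two and three folds are constructed in Sections~\ref{double} and \ref{triple}.

\subsection{Robustness of thick folds}\label{robust}
Near a fold, the function
\begin{equation}\label{split}
x\mapsto g_v(y)-X,\quad\text{where }(X,y)=f^\ell(x,h_u(x)),
\end{equation}
has a non-degenerate critical point. Its critical value is the \emph{splitting}. In a family $(f_p)$, the \emph{velocity} of the fold is the differential of the splitting in $p$, with the itineraries fixed. It is considered up to a non-zero factor.

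\begin{lemma}\label{many}
Let $z$ be the entry point of a thick fold of $f\in\mathcal H$, and $D$ a neighborhood of $z$. For every map $C^2$-close to $f$, the entry points in $D$ of thick folds with the same $\ell$ form a set of dimension greater than $1/2$.
\end{lemma}
\begin{proof}
Leaves depend continuously, in $C^2$, on the itinerary and the map. Let $F(u,v)$ be the critical value of \eqref{split}, for $u,v$ in the convex hulls of two small cylinders containing the given itineraries. These itineraries are interior points, since the fold is thick. At the exit point, $g_v(y)-X$ has non-zero differential and zero derivative along the unstable leaf. So its vertical derivative is non-zero.

The derivative of a critical value is the derivative of the function at the critical point. By Proposition~\ref{hs}(b), Lemma~\ref{gap} thus applies to $F$ for all maps close to $f$. Only countably many zeros of $F$ involve an eventually constant itinerary, and $v$ is a Lipschitz function of the entry point.
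\end{proof}

So $\mathcal U$ is open. To see that it is non-empty, take the affine branches, whose leaves are $y=u$ and $x=v$, and choose $u,v$ not eventually constant. On a small disc around $(0,u)$ put $f(x,y)=(v+x^2-(y-u),x)$. We have embedded three disjoint discs with disjoint images, preserving orientation. This extends to a diffeomorphism supported in the chart.

\subsection{Initial setup}\label{setup}
Let $(f_p)$ be a smooth family in $\mathcal U$, and $J\in\{2,3\}$. Consider $J$ thick folds of $f_{p_*}$ with distinct entry points and times $\ell_i$. An orbit has at most one entry point, so their orbits are distinct. Around the entry points take disjoint discs $D_i\subset{\rm int}R\setminus H$ whose closures contain no other point of these orbits.

For small $s=(s_i)\in(\mathbb R^2)^J$ and $t\in\mathbb R^J$, let $P_{s,t}$ be a smooth family of diffeomorphisms supported in $\bigcup D_i$, with $P_{0,0}={\rm id}$ and
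\[P_{s,t}^{-1}(x,y)=(x-t_i-s_i\cdot(x,y),\,y)\]
near the $i$-th entry point. Put $f_{p,s,t}=P_{s,t}\circ f_p$. This map equals $f_p$ on $V$. Its $\ell_i$-th iterate sends a point $(x,Y)$ near the $i$-th exit point to the graph of a function $g(y)$ if and only if $\Gamma_i(x,Y;g)=t_i$, where
\[\Gamma_i(x,Y;g)=g(y)-X-s_i\cdot(g(y),y),\qquad(X,y)=f_p^{\ell_i}(x,Y).\]

Fix a \emph{base point} $(p^0,s^0,t^0)$ near $(p_*,0,0)$. By Lemma~\ref{many}, we can select a thick fold of $f_{p^0,s^0,t^0}$ near each given one. Normalize its velocity $\omega_i$ to be the $p$-differential of the critical value of $\Gamma_i$ along its unstable leaf. Choose a line through $p^0$, with a coordinate $a$ vanishing at $p^0$. If $J=3$, we also replace $t$ by $t+a\vartheta$ with $\vartheta\in\mathbb R^3$ small. This adds $-a\vartheta_i$ to $\Gamma_i$ and $-\vartheta_i$ to $\omega_i(\partial_a)$, and does not change the maps at $a=0$.

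\medskip
\noindent{\bf (Standing hypothesis for Section~3)}: $\omega_i(\partial_a)\neq0$ for all $i$.
\medskip

By Lemma~\ref{many} and Frostman's lemma, there are measures $\mathsf m_i$ satisfying \eqref{frost}, carried by entry points of folds as close as we wish to the selected ones. Write $u(z_i),v(z_i)$ for the itineraries of the fold with entry point $z_i$. For large $m$ put
\[\e=2^{-m},\qquad\rho=\e^{132},\qquad\delta=\e^{140},\qquad\delta_*=\delta^2,\]
and let $|s-s^0|\le\e$. We make the following random choices.
\begin{itemize}
\item[(i)] $z=(z_i)$ has law $\prod\mathsf m_i$.
\item[(ii)] $w$ consists of the first $m$ letters of $v(z_1)$ followed by the last $m$ letters of $u(z_2)$.
\item[(iii)] $u$, $v$ and, if $J=3$, $v'$ are drawn independently from the uniform Bernoulli measures on cylinders of diameter $\asymp\e$ containing $u(z_1)$, $v(z_2)$ and $v(z_3)$ respectively.
\item[(iv)] If $J=3$, $w'$ consists of the first $150m$ letters of $v$ followed by the last $30m$ letters of $u(z_3)$.
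\end{itemize}
Implied constants may depend on the base point and on the $\mathsf m_i$, but not on $m$, $s$ or these choices.

\subsection{Orbits through two folds}\label{double}
For functions $h,g$ which are $C^3$-close to $h_u,g_v$, define
\begin{align*}
G_1(x_1,x_2)&=\Gamma_1\bigl(x_1,h(x_1);A_w(x_2,\cdot)\bigr),\\
G_2(x_1,x_2)&=\Gamma_2\bigl(x_2,B_w(x_2,y_1);g\bigr).
\end{align*}
Here $y_i$ denotes the value of $y$ in $\Gamma_i$. The equation $G_1=t_1$ says that $(x_1,h(x_1))$ passes the first fold, follows $w$, and arrives at $(x_2,B_w(x_2,y_1))$. The equation $G_2=t_2$ says that it then passes the second fold and lands on the graph of $g$.

Each $G_i$ is close to a function of $x_i$ alone with a non-degenerate critical point. Let $c$ range over a small interval around $c_0=-\omega_2(\partial_a)/\omega_1(\partial_a)$. Then $L=cG_1+G_2$ has a unique critical point there, and its Hessian is close to a fixed invertible diagonal matrix. Let $\cL(c,p)$ be the critical value. Denoting derivatives by subscripts, we have at the critical point
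\[\cL_c=G_1,\qquad\cL_{cc}=-\nabla G_1\cdot(D^2L)^{-1}\nabla G_1 .\]
Now $\partial_2G_1\asymp\partial_xA_w$ and $\partial_1G_1=-\partial_1G_2/c=O(\partial_yB_w)$. The second is much smaller than the first by Proposition~\ref{hs}(a). So $|\cL_{cc}|\asymp(\partial_xA_w)^2$, and
\begin{equation}\label{Lcc}
\nabla G_1,\nabla G_2=O(\e^2),\qquad\e^5\lesssim|\cL_{cc}|\lesssim\e^4 .
\end{equation}

When $\cL_c=t_1$ has a solution $c$, it is unique, and we put
\[\tau(h,g,t_1)=\cL-ct_1.\]
This is a critical value of $G_2$ on the curve $\{G_1=t_1\}$, with Lagrange multiplier $c$. The critical point is non-degenerate, since $D^2L$ takes the value $-\cL_{cc}\det D^2L$ on the tangent vector $(\partial_2G_1,-\partial_1G_1)$. Therefore, for $t_2=\tau$, \emph{the image of the graph of $h$ is quadratically tangent to the graph of $g$}. If $h,g$ are leaves, this is a fold with velocity $d_p\cL$, which is close to $c\,\omega_1+\omega_2$.

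Suppose $c$ lies in the middle half of its interval. By \eqref{Lcc}, $\tau$ remains defined when $(h,g,t_1)$ changes by $O(\e^6)$ in $C^3$. Differentiating the critical value gives
\begin{equation}\label{env}
\dot\tau=\beta\,\dot h(x_1)+\beta'\,\dot g(y_2)-c\,\dot t_1 .
\end{equation}
Here $\beta=c\,\partial_Y\Gamma_1+O(\e^2)$ is close to a non-zero constant, and $\beta'=1-s_2\cdot(1,0)$.

Now take $h=h_u$, $g=g_v$ and $p=p^0$. We have $\cL_a=c\,\partial_aG_1+\partial_aG_2$, and $\cL_{ac}=\partial_aG_1+O(\e^2)$ is bounded away from zero. Hence $\cL_a$ has a unique zero $\bar c$. It lies in the middle half of the interval if the supports of the $\mathsf m_i$ are small. Let $\Phi^0=\Phi^0(s;u,v)\in\mathbb R^2$ be the value of $(G_1,G_2)$ at the critical point for $\bar c$. For $(t_1,t_2)=\Phi^0$ there is a fold whose velocity vanishes on $\partial_a$.

\begin{lemma}\label{Phi}
The map $\Phi^0$ satisfies {\rm (K1)}. For fixed $z$ and $s$,
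\begin{equation}\label{lip}
\begin{split}
\Phi^0(u,v)-\Phi^0(\tilde u,\tilde v)={}&\bigl(C_1(u-\tilde u),\,C_2(v-\tilde v)\bigr)\\
&+O\bigl(\e^{4/5}(|u-\tilde u|+|v-\tilde v|+\delta_*)\bigr),
\end{split}
\end{equation}
where $C_1,C_2$ depend on the data and $|C_i|\asymp1$.
\end{lemma}
\begin{proof}
The equations $\nabla L=0$, $\partial_aL=0$ for $(x_1,x_2,c)$ have a uniformly invertible Jacobian. So their solution has bounded $s$-derivatives, and is Lipschitz in $(G_1,G_2)\in C^2$.

The function $G_i$ is $O(\e)$-close in $C^0$, and $O(\e^\gamma)$-close in $C^2$, to the function defining the fold $z_i$, whose critical value is $t^0_i$. Thus $\Phi^0_i(s^0)=t_i^0+O(\e)$, and the orbit passes within $O(\e^\gamma)$ of $z_i$. By \eqref{Lcc}, $d\Phi_i^0=\partial_sG_i\,ds+O(\e^2)=-z_i\cdot ds_i+O(\e^\gamma)$.

Put $\Delta=|u-\tilde u|+|v-\tilde v|\lesssim\e$. At a fixed point $(x_1,x_2)$, Proposition~\ref{hs}(b) shows that the change of $(G_1,G_2)$ is the main term of \eqref{lip} plus $O(\e^2\Delta)$. The solution moves by $O(\Delta^\gamma)$, which by \eqref{Lcc} contributes $O(\e^2\Delta^\gamma+\Delta^{2\gamma})$. This is $O(\e^{4/5}(\Delta+\delta_*))$, since $\delta_*^{\gamma-1}\le\e^{-1}$.
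\end{proof}

\subsection{Orbits through three folds}\label{triple}
Let $J=3$ and $p=a$. With $t_1$ fixed, differentiation gives
\begin{equation}\label{tau}
\tau'=\cL_a,\qquad\tau''=\cL_{aa}-\cL_{ac}^2/\cL_{cc}.
\end{equation}
Let $\Theta$ be the last expression for $h_u,g_v$ at $(c,a)=(\bar c,0)$. Then $|\Theta|\asymp1/|\cL_{cc}|$ is large. To cancel it we replace $g_v$ by a preimage of the leaf $v'$. Put
\[G_3(x,y,a)=\Gamma_3\bigl(x,B_{w'}(x,y);g_{v'}\bigr).\]
If $x_3(y,a)$ solves $G_3=t_3$, then the graph of
\[\hat g(y,a)=A_{w'}(x_3(y,a),y)\]
follows $w'$, passes the third fold, and lands in the leaf $v'$.

Let $\bar y$ be the value of $y_2$ in the definition of $\Phi^0$. Let $\bar x$ be the critical point of $G_3(\cdot,\bar y,0)$, and $\Phi_3^0$ the critical value. At $(\bar x,\bar y,0)$ put
\[\kappa=\partial_x^2G_3,\qquad\nu=\partial_aG_3,\qquad\alpha=\beta'\partial_xA_{w'}.\]
Then $|\kappa|\asymp|\nu|\asymp1$ and $\e^{181}\lesssim\alpha\lesssim\e^{180}$. Using real cube roots, and evaluating $\cL$ at $(\bar c,0)$, define
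\begin{equation}\label{chi}
\chi=\Bigl(\frac{\alpha\nu^2}{\kappa^2\Theta}\Bigr)^{1/3},\quad
e=-\frac{\alpha\nu}{\kappa\chi}=-\Bigl(\frac{\alpha^2\Theta\nu}{\kappa}\Bigr)^{1/3},\quad
\sigma=-\frac{e\,\cL_{cc}}{\cL_{ac}} .
\end{equation}
By \eqref{Lcc},
\begin{equation}\label{sizes}
\e^{62}\lesssim|\chi|\lesssim\e^{61},\qquad|e|\lesssim\e^{118},\qquad|\sigma|\asymp\chi^2\lesssim\e^{122}.
\end{equation}
We take the solution $x_3$ close to $\bar x+\chi$, and set
\[\Phi=\bigl(\Phi^0_1+\sigma,\ \Phi^0_2-\bar c\sigma,\ \Phi_3^0+\kappa\chi^2/2\bigr).\]

\begin{prop}\label{flat}
Suppose $|t_1-\Phi_1|\le2\delta$ and $|t_3-\Phi_3|\le2\delta$. For $|a|\le\rho$, the functions $\hat g$ and $\tau(a)=\tau(h_u,\hat g,t_1)$ are well defined and smooth, and
\[\tau(0)=\Phi_2+O(\delta),\qquad\tau'(0)=O(\e^2\rho),\qquad\tau''(a)=O(\e^2).\]
As a function of $y$, $\hat g-g_v$ is $O(\e^{150})$ in $C^3$. The first derivatives of $\hat g$ in $(s,t_3)$ are $O(\e^{118})$.
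\end{prop}

The proof is given in Section~\ref{pf1}. Note that along $t_2=\tau(a)$ there is a persistent fold between the leaves $u$ and $v'$.

\section{Estimates on measures and proofs of the main results}
In Sections~\ref{sums} and \ref{near} we show that almost every perturbation has the orbits of Section~3. The theorems are proved in Sections~\ref{pfC} and \ref{pfAB}. Two computations are postponed to Sections~\ref{pf1} and \ref{pf2}.

\subsection{Sums of velocities}\label{sums}
\begin{prop}\label{sum}
Suppose two thick folds of $f_{p_*}$ have linearly independent velocities $\omega',\omega''$, and let $\eta>0$. For every $p$ near $p_*$ and almost every $(s,t)$ in a fixed neighborhood of $0$, the map $f_{p,s,t}$ has a thick fold with entry point in $D_2$ and velocity $\eta$-close to $\omega'+\omega''$.
\end{prop}
\begin{proof}
Choose $\partial_a$ with $\omega'(\partial_a)=1$ and $\omega''(\partial_a)=-1$. At any base point near $(p_*,0,0)$ the standing hypothesis holds, and $c_0\omega_1+\omega_2$ is close to a non-zero multiple of $\omega'+\omega''$. The conclusion is an open condition by Lemma~\ref{many}. By Lebesgue's density theorem, it suffices to show that it holds on a set of $(s,t)$ with positive upper density at $(s^0,t^0)$.

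Apply Lemma~\ref{kak} to $\Psi=\Phi^0$. By \eqref{lip}, the event in (K2) confines $u$ and $v$ to intervals of lengths $O(\theta_1\e)$ and $O(\theta_2\e)$. Given $\tilde\Psi$ and $s$, the event in (K3) confines them to intervals of length $O(\delta_*)$. So Proposition~\ref{hs}(b) gives (K2), and bounds the probability in (K3) by $O((\delta_*/\e)^{2\gamma})$. This suffices, as $558(1-\gamma)<1/8$.

Let $I_1,I_2$ be the convex hulls of cylinders of diameter $\asymp\e^{200}$ containing $u,v$. With probability tending to $1$, both $u$ and $v$ are at distance at least $\e^{250}$ from the endpoints. Assume this, and let $(s,t)$ be in the tube. The function $F(\tilde u,\tilde v)=\tau(h_{\tilde u},g_{\tilde v},t_1)-t_2$ is defined on $I_1\times I_2$, and $F(u,v)=O(\delta_*)$. By \eqref{env} and Proposition~\ref{hs}(b), Lemma~\ref{gap} applies. It gives a zero of $F$ whose itineraries are not eventually constant. This is the required fold.
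\end{proof}

\subsection{Nearly persistent folds}\label{near}
\begin{prop}\label{almost}
Let $(f_a)$ be a smooth one-parameter family, and consider three thick folds of $f_{a_*}$ with distinct entry points. Let $\eta>0$. For almost every $(a_0,s,t,\vartheta)$ in a neighborhood of $(a_*,0,0,0)$ independent of $\eta$, there are $\rho<\eta$ and a smooth function $\phi$ on $[a_0-\rho,a_0+\rho]$ such that
\[|\phi^{(j)}|<\eta\rho^{2-j}\qquad(j=0,1,2),\]
and the family $a\mapsto f_{a,s,\,t+a\vartheta+(0,\phi(a),0)}$ has a persistent fold on this interval, with entry point in $D_3$.
\end{prop}
\begin{proof}
Let $\mathcal G$ be the interior of the set where the conclusion holds. Fix $a_0$. After translating $a$ and shearing $(t,\vartheta)$, we may assume $a_0=0$. By the theorems of Fubini and Lebesgue, it suffices to show that for every $(s^0,t^0)$ and almost every $\vartheta$, the $(s,t)$-slice of $\mathcal G$ has positive upper density at $(s^0,t^0)$.

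The standing hypothesis holds for $\vartheta$ outside three hyperplanes. We fix $\vartheta_1,\vartheta_2$ and let $\vartheta_3$ range over a compact interval, avoiding these hyperplanes. Among the quantities entering \eqref{chi}, only $\nu$ depends on $\vartheta_3$, and $\partial\nu/\partial\vartheta_3=-1$.

Draw $\varsigma_1,\varsigma_3$ independently and uniformly from $[-\delta,\delta]$. Put $\Psi_1=\Phi_1+\varsigma_1$ and $\Psi_3=\Phi_3+\varsigma_3$, and let $\Psi_2$ be the value of $\tau(0)$ for $(t_1,t_3)=(\Psi_1,\Psi_3)$. Then $\Psi=\Phi+O(\delta)$.

For $(s,t)$ in the tube of $\Psi$, \eqref{env} and Proposition~\ref{flat} give $\tau(0)-t_2=O(\delta^2)$. So $\phi=\tau-t_2$ satisfies $\phi^{(j)}=O(\e^2\rho^{2-j})$. As $\tau$ depends continuously on all parameters, the tube lies in $\mathcal G$ for large $m$. It remains to check the hypotheses of Lemma~\ref{kak} for infinitely many $m$.

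\smallskip
\noindent\emph{Conditions {\rm (K1)} and {\rm (K2)}.}
The logarithmic $s$-derivatives of the quantities in \eqref{chi} are $O(\e^{-5})$. So $\sigma$ and $\kappa\chi^2$ are $O(\e^{100})$ in $C^1$. Condition (K1) for $\Psi_1$ follows from Lemma~\ref{Phi}, and for $\Psi_3$ from the same argument applied to the critical value $\Phi_3^0$. Differentiating the critical value $\Psi_2$ gives
\[d\Psi_2=c\,(\partial_sG_1\,ds-d\Psi_1)+\partial_sG_2\,ds+O(\e^{118})=-z_2\cdot ds_2+O(\e^\gamma).\]
For fixed $(u,v)$, the critical value $\Phi_3^0$ is bi-Lipschitz in $v'$ by Proposition~\ref{hs}(b). With \eqref{lip} and \eqref{sizes}, this gives (K2).

\smallskip
\noindent\emph{Condition {\rm (K3)}.}
Fix $z$, $s$, the choices defining $\tilde\Psi$, and $v$. Call $(\vartheta_3,u,v',\varsigma)$ a \emph{solution} if $|\Psi(s)-\tilde\Psi(s)|\le2\delta^2$.

For a solution, \eqref{lip} and \eqref{sizes} give $|u-\tilde u|+|v-\tilde v|\lesssim\e^{122}$. Since $w'$ and $\tilde w'$ share their last $30m$ letters, also $|v'-\tilde v'|\lesssim\e^{30}$. By Proposition~\ref{hs}(c) and \eqref{Lcc}, the numbers $\bar c,\cL_{ac},\cL_{cc},\Theta,\kappa,\nu$ agree with those of $\tilde\Psi$ up to relative errors $O(\e^{29})$. Likewise, evaluating $\beta'\partial_xA_{w'}$ at the point $(\bar x,\bar y)$ of $\tilde\Psi$ changes $\alpha$ by a relative error $O(\e^{28})$.

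Consequently, up to $O(\delta)$, the number $\kappa\chi^2$ depends only on $\vartheta_3$, and $\sigma-\tilde\sigma$ equals $\Xi\tilde\nu^{1/3}$, where $\Xi$ depends only on the fixed data. The first two coordinates of $\Psi-\tilde\Psi$ then give
\begin{equation}\label{mars}
\Phi^0(u,v)-\Phi^0(\tilde u,\tilde v)=-\Xi\,\tilde\nu^{1/3}\,(1,-\tilde c)+O(\delta),
\end{equation}
where $\tilde c$ is the value of $\bar c$ for $\tilde\Psi$.

By \eqref{lip} and \eqref{mars}, $|v-\tilde v|\lesssim|\Xi|+\delta$. Take two solutions, let $\Delta$ be the difference of their values of $\Xi\tilde\nu^{1/3}$, and subtract their equations \eqref{mars}. By \eqref{lip}, the first coordinate shows that their values of $u$ differ by $O(|\Delta|+\delta)$. The second coordinate then gives $|\Delta|\lesssim\e^{4/5}(|\Delta|+\delta)+\delta$, so $|\Delta|\lesssim\delta$. Hence the values of $\vartheta_3$ occurring in solutions lie in an interval of length
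\[O\bigl(\min\{1,\delta/|v-\tilde v|\}\bigr).\]
By Proposition~\ref{hs}(b) and a dyadic decomposition, the mean of this bound over $v$ is $O((\delta/\e)^\gamma)$.

Now fix $\vartheta_3$ as well. The value $\Phi_3^0$ depends on $u$ only through $\bar y$, by $O(\e^{180})$. So the third coordinate confines $v'$ to an interval of length $O(\delta)$. Given $v'$, any two solutions have values of $t_1$, $t_3$ and $\tau(0)$ within $O(\delta^2)$, and hence functions $\hat g$ within $O(\delta^2)$. By \eqref{env}, $u$ is confined to an interval of length $O(\delta^2)$. Given $(u,v')$, the admissible $\varsigma$ have probability $O(\delta^2)$.

Altogether, the integral over $\vartheta_3$ of the probability in (K3) is
\[\lesssim(\delta/\e)^{2\gamma}(\delta^2/\e)^\gamma\delta^2=\e^{-557(1-\gamma)}(\delta^2/\e)^3\le\e^{-1/8}(\delta_*/\e)^3.\]
By Fatou's lemma, for almost every $\vartheta_3$ condition (K3) holds along a subsequence of $m$, with a constant depending on $\vartheta_3$.
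\end{proof}

\subsection{Proof of Theorem C}\label{pfC}
All our perturbations have the form $({\rm id}+\xi_a)\circ f_a$, with $\xi_a$ a smooth family of vector fields supported in ${\rm int}R\setminus H$. Let $\|\xi\|_{d,N}$ be the supremum of the derivatives of order at most $d$ in $a$ and at most $N$ in $z$.

Consider a property of families on cubes which is inherited by subcubes. Call it \emph{attainable} from $(f_a)_{a\in Q}$ if, for all $N$ and $\eta>0$, some perturbation with $\|\xi\|_{d,N}<\eta$ has the property on finitely many disjoint cubes filling $Q$ up to measure $\eta$. Arbitrarily small perturbations on finitely many fixed disjoint cubes can be joined by cutoff functions of $a$, with an arbitrarily small loss of measure. This has two consequences.
\begin{itemize}
\item[(L)] A property attainable near almost every parameter is attainable.
\item[(T)] If $\mathcal P$ is attainable, and $\mathcal P'$ is attainable from every family with $\mathcal P$, then $\mathcal P'$ is attainable.
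\end{itemize}

By (L) and Lemma~\ref{many}, Theorem~C follows from the next statement. \emph{Let $D\subset{\rm int}R\setminus H$ be an open set containing the entry point of a thick fold of each $f_a$. Then a persistent fold with entry point in $D$ is attainable by perturbations supported in $D$.}

\smallskip
\noindent\emph{The case $d=2$, $k=1$.}
By (L) we work near a parameter $a_*$, with three folds whose discs lie in $D$. By Fubini's theorem there are arbitrarily small $(s,t,\vartheta)$ for which the conclusion of Proposition~\ref{almost} holds at almost every $a_0$, for every $\eta$.

Given $\eta,\eta'>0$, Vitali's theorem provides finitely many disjoint intervals as in that proposition, covering all but measure $\eta'$. On each, multiply $\phi$ by a rescaled bump function equal to $1$ on a proportion $1-\eta'$ of the interval. The sum of these products has $C^2$ norm at most $C(\eta')\eta$. Add it to $t_2$, choosing first $\eta'$ and then $\eta$ small.

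\smallskip
\noindent\emph{The case $d=1$.}
Fix $N$ and $\eta$. Say that $\mathcal P_j$ holds at a parameter if there exist the following.
\begin{itemize}
\item[$\circ$] Vector fields $X_0,\dots,X_k$ supported in $D$, of $C^N$ norm less than $1$.
\item[$\circ$] At most $j$ thick folds with entry points in $D$, whose velocities in the family $(a,b)\mapsto({\rm id}+\sum b_iX_i)\circ f_a$, at $b=0$, have a linear combination $\omega$ with $|\omega_a|<\eta\max_i|\omega(\partial_{b_i})|$.
\end{itemize}
Here $\omega_a$ is the restriction of $\omega$ to the $a$-directions. The condition is open by Lemma~\ref{many}.

Property $\mathcal P_{k+1}$ holds everywhere. Indeed, take $k+1$ distinct thick folds, and let $X_i$ be horizontal and non-zero at the $i$-th entry point and supported near it. The $b$-parts of the velocities are independent, and a non-trivial combination of their $a$-parts vanishes.

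Suppose $\mathcal P_j$ holds at $a_*$, with $j\ge2$. If the velocities are dependent, or a coefficient vanishes, then $\mathcal P_{j-1}$ holds near $a_*$. Otherwise write $\omega=\omega'+\omega''+\cdots$, absorbing the coefficients, and apply Proposition~\ref{sum} with $p=(a,b)$. By Fubini's theorem there are arbitrarily small $(s,t)$ for which an open set of $a$, of full measure near $a_*$, has a thick fold with velocity close to $\omega'+\omega''$. The other $j-2$ folds have nearby replacements by Lemma~\ref{many}. Thus $P_{s,t}\circ f_a$ satisfies $\mathcal P_{j-1}$ on that set, with the fields $(P_{s,t})_*X_i$. By (L) and (T), $\mathcal P_1$ is attainable.

Where $\mathcal P_1$ holds at $a_0$, the implicit function theorem makes the fold persistent along a graph $b_i=\phi(a)$, with the other $b$-coordinates zero, $\phi(a_0)=0$ and $|D\phi|<\eta$ near $a_0$. Vitali's theorem and rescaled bump functions now give persistent folds outside measure $O(\eta')$, by a perturbation with $\|\xi\|_{1,N}\le C(\eta')\eta$. Since $N$ and $\eta$ were arbitrary, the proof is complete.\qed

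\subsection{Proofs of Theorems A and B}\label{pfAB}
Let $(k,d)$ be as in Theorem~C. Near the entry point $(g_v(y(a)),y(a))$ of a persistent tangency, the image of the unstable leaf is a graph $x=\varphi(y,a)$. The tangency has \emph{order at least $n$} if $\varphi-g_v=O(|y-y(a)|^{n+1})$. A horizontal shift supported near the entry point adds to $\varphi$ any small function of $(y,a)$.

\begin{prop}\label{order}
For every $n$, a persistent tangency of order at least $n$ is attainable from every smooth family in $\mathcal U$.
\end{prop}

The proof is given in Section~\ref{pf2}. For a family $f$ put
\[E_j(f)=\{a\colon S_n(f_a)>n\Lambda_n\text{ for some }n\ge j\}.\]
Hyperbolic sinks persist, so $\mathcal O_j=\{f\colon|E_j(f)|>1-1/j\}$ is open in each of our spaces. The sets $E_j$ decrease, so every family in $\bigcap\mathcal O_j$ satisfies \eqref{fast}. Smooth families are dense. It therefore suffices to bring a smooth family into $\mathcal O_j$ by a perturbation small in a given norm $\|\cdot\|_{d,N}$.

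By Proposition~\ref{order} we may work on a cube carrying a persistent tangency of order at least $N+d$. Subtract from $\varphi$ the product of $\varphi-g_v$ with a bump function of $(y-y(a))/\varrho$. This perturbation has norm $O(\varrho)$. After it, $\varphi=g_v$ for $|y-y(a)|\le2\varrho$.

Let $W$ consist of the first $m$ letters of $v$ followed by the last $m$ letters of $u$. For large $m$ and $|y-y(a)|\le2\varrho$, there is a unique $x$ near the exit point such that $f_a^\ell(x,B_W(x,y))$ has the form $(X,y)$. By Proposition~\ref{hs}(c), the function $A_W(x,y)-X$ of $(y,a)$ tends to $g_v-\varphi=0$ in $C^\infty$ as $m\to\infty$. Shift horizontally by this function. Then all the points $(A_W(x,y),y)$ with $|y-y(a)|\le\varrho$ have period $n=2m+\ell$. This is the least period when $2m>\ell$, because the orbits spend $2m$ consecutive steps in $V$ and then leave it.

Let $\mathsf A$ be the derivative of the return map at such a point. It has the eigenvalue $1$, and $\det\mathsf A=O(\partial_yB_W/\partial_xA_W)$ is small. Its lower left entry $\mathsf A_{21}$ is non-zero, since the horizontal direction is sent close to the unstable leaf by $W$, and then close to the stable leaf.

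Finally, shift horizontally by $\eta\sin(K(y-y(a)))$. The points at the zeros of the sine remain periodic. Their determinants are unchanged, and their traces become $1+\det\mathsf A\pm\eta K\mathsf A_{21}$, with alternating signs. For small $\eta$, every second one is a hyperbolic sink. Choose $K$ so that there are more than $n\Lambda_n$ of them, and then $\eta$ small. If $n\ge j$, the whole cube lies in $E_j$. Joining these perturbations by cutoff functions of $a$ gives a family in $\mathcal O_j$.\qed

\subsection{Proof of Proposition~\ref{flat}}\label{pf1}
Substitute $x=\bar x+\chi X$ and $a=\chi^2\hat a$. The dependence of $G_3$ on $y$ is $O(\e^{180})$ with all derivatives, and $\delta/\chi^2\lesssim\e^{16}$. Hence, in any fixed $C^N$ norm in $(X,y,\hat a)$,
\[\chi^{-2}(G_3-t_3)=\tfrac12\kappa(X^2-1)+\nu\hat a+O(\e^{16}).\]
So for small $\hat a$ the solution $x_3$ is given by
\[X=\sqrt{1-2\nu\hat a/\kappa}+O(\e^{16}).\]
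Note that $|a|\le\rho$ implies $|\hat a|\lesssim\e^8$. Write
\[\hat g-g_v=\bigl(A_{w'}(\bar x,y)-g_v(y)\bigr)+\chi X\int_0^1\partial_xA_{w'}(\bar x+\theta\chi X,y)\,d\theta .\]
The first term is $O(\e^{150})$ and $\partial_xA_{w'}$ is $O(\e^{180})$, both with all derivatives. Since $|\partial_xG_3|\asymp|\chi|$ at $x_3$, the first derivatives of $x_3$ in $(s,t_3)$ are $O(1/|\chi|)$. This proves the assertions on $\hat g$.

Replacing $g_v$ by $\hat g$ adds $E=\beta'(\hat g-g_v)(y_2,a)$ to $L$. Together with their derivatives in $(x_1,x_2)$, we have $E=O(\e^{150})$ and $E_a=O(\e^{118})$. Where $y_2-\bar y=O(\e^{118})$, the integral above equals $\alpha/\beta'+O(\e^{180}|\chi|)$. At such points, \eqref{chi} and the formula for $X$ give
\begin{equation}\label{E}
\begin{split}
E_a|_{a=0}&=-\frac{\alpha\nu}{\kappa\chi}+O(\e^{118+16})=e+O(\e^{134}),\\
E_{aa}&=-\frac{\alpha\nu^2}{\kappa^2\chi^3}+O(\e^{-6+8})=-\Theta+O(\e^2).
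\end{split}
\end{equation}

Let $\cL$ and $\hat\cL$ be the critical values of $L$ and $L+E$. The critical points differ by $O(\e^{150})$. For parameters $\pi,\pi'\in\{a,c\}$ we have $\cL_\pi=L_\pi$ and $\cL_{\pi\pi'}=L_{\pi\pi'}-\nabla L_\pi\cdot(D^2L)^{-1}\nabla L_{\pi'}$, and likewise for $\hat\cL$. Therefore $\hat\cL,\hat\cL_c,\hat\cL_{cc}$ differ from $\cL,\cL_c,\cL_{cc}$ by $O(\e^{150})$, and
\begin{gather*}
\hat\cL_a=\cL_a+E_a+O(\e^{150}),\qquad\hat\cL_{ac}=\cL_{ac}+O(\e^{118}),\\
\hat\cL_{aa}=\cL_{aa}+E_{aa}+O(\e^{118}).
\end{gather*}

Put $c_1=\bar c-e/\cL_{ac}(\bar c,0)$. Then $\hat\cL_c(c_1,0)=\Phi^0_1+\sigma+O(\e^{150})=t_1+O(\delta)$. By \eqref{Lcc}, the equation $\hat\cL_c=t_1$ has a smooth solution $c(a)$ for $|a|\le\rho$, with
\[c(0)=c_1+O(\e^{135}),\qquad c(a)=c(0)+O(\e^{127}).\]
In particular $c(a)-\bar c$ and $y_2-\bar y$ are $O(\e^{118})$, so \eqref{E} applies. From \eqref{tau} for $\hat\cL$, and $\cL_a(\bar c,0)=0$, we obtain
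\begin{align*}
\tau(0)&=\cL(\bar c,0)-\bar ct_1+O(\e^{150})=\Phi_2^0-\bar c\sigma+O(\delta),\\
\tau'(0)&=\cL_{ac}(\bar c,0)(c_1-\bar c)+e+O(\e^{134})=O(\e^{134}),\\
\tau''(a)&=\Theta+E_{aa}+O(\e^{118-10})=O(\e^2).
\end{align*}
Since $\e^{134}=\e^2\rho$, the proof is complete.\qed

\subsection{Proof of Proposition~\ref{order}}\label{pf2}
We follow the method of \cite{GTS}, keeping track of the parameter. The case $n=1$ is Theorem~C. By (T), it suffices to pass from a persistent tangency of order at least $n$ to one of order at least $n+1$.

Let $\zeta(a)=\partial_y^{n+1}(\varphi-g_v)(y(a),a)$. After adding a suitable small multiple of $(y-y(a))^{n+1}$ to $\varphi$, we have $\zeta\ne0$ almost everywhere. By (L) we may assume $\zeta\ne0$ on the cube. Apply the statement in Section~\ref{pfC} locally, with $D$ disjoint from the orbit of the tangency. We may then assume that there is also a persistent fold on another orbit, with itineraries $u',v'$.

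Near the exit point of this fold, the preimage of the leaf $v'$ is a graph $y=\psi(x,a)$, quadratically tangent to $h_{u'}$. A perturbation near its entry point replaces $\psi$ by $\psi+\phi(a)$, for any $C^\infty$-small $\phi$.

Let $w$ consist of the first $m$ letters of $v$ followed by the last $m$ letters of $u'$. Let $x(a)$ be the critical point of $\psi-B_w(\cdot,y(a))$, and $2\kappa$ the second derivative there. At $(x(a),y(a))$ put $\alpha=\partial_xA_w$ and $b=\partial_yB_w$. Let $C_j\ne0$ be the $j$-th derivative of $\sqrt{1+Y}$ at $0$. Define functions $\chi,\theta,\phi$ of $a$ by
\begin{gather*}
\chi^{2n+1}=C_{n+1}\frac{\alpha}{\zeta}\Bigl(\frac b\kappa\Bigr)^{n+1},\qquad\theta=\frac{\kappa\chi^2}{b},\\
\phi=B_w(x(a),y(a))-\psi(x(a))-\kappa\chi^2 .
\end{gather*}
Then $C_{n+1}\alpha\chi\theta^{-n-1}=\zeta$ and $|\theta|^{2n+1}\asymp\alpha^2b$. So $\chi$ and $\theta$ are exponentially small in $m$. By Proposition~\ref{hs}(c), the derivatives of $\log|\chi|$ and $\log|\theta|$ are $O(m)$. Hence $\chi,\theta,\phi$ are $o(1)$, where $o(1)$ means convergence to zero with all derivatives as $m\to\infty$.

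Substitute $x=x(a)+\chi X$ and $y=y(a)+\theta Y$. By Proposition~\ref{hs}(c) again,
\begin{align*}
B_w(x,y)-\psi(x)-\phi&=\kappa\chi^2\bigl(1+Y-X^2+o(1)\bigr),\\
A_w(x,y)-A_w(x(a),y)&=\alpha\chi\bigl(X+o(1)\bigr).
\end{align*}
The first expression vanishes along a curve $X=\sqrt{1+Y}+o(1)$. On this curve, $A_w(x,y)$ is a function $\hat g(y,a)$ whose graph is a preimage of a piece of the leaf $v'$. At $y=y(a)$,
\[\partial_y^j(\hat g-g_v)=\alpha\chi\theta^{-j}(C_j+o(1))+o(1).\]
This is $o(1)$ for $j\le n$, and $\zeta+o(1)$ for $j=n+1$. So the Taylor polynomial of $\hat g-\varphi$ at $y(a)$, of degree $n+1$, has coefficients $o(1)$. Adding it to $\varphi$ gives a persistent tangency of order at least $n+1$ between the leaves $u$ and $v'$.\qed

\end{document}
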